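\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bb}{\pmb{b}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{prop}{Proposition}

\begin{document}
\title{Codes of layers and the width of orbits on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The orbits of a compact group of orthogonal matrices slice the unit sphere of $\R^d$ into layers. When the orbit space has dimension $c$, we select about $\log(c/k)$ subspaces of dimension $k$ whose layers are nearly orthogonal to one another. It follows that every orbit lies within distance $O(1/\sqrt{\log(2c/k)})$ of a subspace of codimension $k$, for every $k\le c$, and that the quotient of the sphere has diameter at least $\pi/2-O(c^{-\alpha})$. We also show that every finite transitive set of unit vectors fits in a cube of side $O(1/\sqrt{\log d})$. These results settle a conjecture of Dunbar, Greenwald, McGowan and Searle, previously known for finite groups, and two conjectures of Sah, Sawhney and Zhao.
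\end{abstract}

\section{Introduction}

How evenly can one orbit of a group be spread over a sphere? In communications, the orbits of finite groups are Slepian's group codes \cite{Slepian}. In discrete geometry they are called transitive sets, and one asks how thin a slab or how small a box can hold them. In Riemannian geometry, the quotients $S^{d-1}/G$ by compact groups are the local models for the singularities of orbit spaces, and the question concerns their diameter.

Greenwald \cite{Greenwald} bounded this diameter from below in each dimension, for nontransitive actions. Gorodski, Lange, Lytchak and Mendes \cite{GLLM} obtained a positive bound independent of the dimension. Dunbar, Greenwald, McGowan and Searle \cite[Conjecture 5.4]{DGMS} conjectured that the diameter approaches $\pi/2$ as the dimension of the quotient grows. Green \cite{Green} proved this for finite groups, by showing that a finite transitive subset of $S^{d-1}$ has width $O(1/\sqrt{\log d})$. Sah, Sawhney and Zhao \cite{SSZ} showed that such a set is within $O(1/\sqrt{\log(d/k)})$ of a subspace of codimension $k$, provided $k\le d/(\log d)^C$. They conjectured that the restriction on $k$ can be dropped, and that the set always fits in a cube of side $O(1/\sqrt{\log d})$.

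In this paper we prove these three conjectures. Let $G\le O(d)$ be compact, let $c=d-\max_v\dim Gv$ be the dimension of $\R^d/G$, and let $v$ be a unit vector. Throughout, $C$ denotes an absolute constant that may change from line to line.
\begin{itemize}
\item For every $1\le k\le c$ there is a $k$-dimensional subspace $W$ whose orthogonal projection $P_W$ satisfies
\begin{equation}\label{eq:cyl}
\max_{g\in G}|P_Wgv|\le \frac{C}{\sqrt{\log(2c/k)}}.
\end{equation}
\item For an absolute constant $\alpha>0$,
\begin{equation}\label{eq:diam}
\diam(S^{d-1}/G)\ge \pi/2-8c^{-\alpha}.
\end{equation}
For large $d$, the diameter is either $0$ or at least $\pi/4$.
\item If $G$ is finite, there is an orthonormal basis $w_1,\dots,w_d$ with
\begin{equation}\label{eq:cube}
\max_{g,i}|\langle gv,w_i\rangle|\le \frac{C}{\sqrt{\log 2d}}.
\end{equation}
\end{itemize}
The bounds (\ref{eq:cyl}) and (\ref{eq:cube}) are optimal up to the constant. For finite groups, (\ref{eq:diam}) replaces the error $1/\sqrt{\log d}$ of \cite{Green} by a power of $d$.

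Our construction resembles the method of Torezzan, Costa and Vaishampayan \cite{TCV}. They slice the sphere into flat tori, select well separated layers by means of a spherical code in the space of layers, and then work inside each layer. We make a similar selection among the orbits of an arbitrary compact group.

Several tools are borrowed. The use of geometrically spaced scales with Selberg's inequality, and the reduction to primitive groups, come from \cite{Green}. Random subspaces were brought to this problem in \cite{SSZ}, and a reduction to simple factors of the identity component appears in \cite{GLLM}. Like \cite{Green} and \cite{SSZ}, we rely on the classification of finite simple groups.

The paper is organized as follows. Layer codes are defined in Sec.~\ref{sec:fol} and constructed for four families of actions in Sec.~\ref{sec:con}. Primitive groups are described in Sec.~\ref{sec:prim}, and Sec.~\ref{sec:gen} assembles a layer code for any compact group. The bounds (\ref{eq:cyl}) and (\ref{eq:diam}) are derived in Sec.~\ref{sec:bounds}, and (\ref{eq:cube}) in Sec.~\ref{sec:cube}.

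\section{Slicing the Sphere by Orbits}
\label{sec:fol}

Let a compact group $G$ act orthogonally on a Euclidean space $V$. For sets $X,Y$ of unit vectors put
$$\rho(X,Y)=\sup\{|\langle gx,y\rangle| : g\in G,\ x\in X,\ y\in Y\}.$$
A subspace in either argument stands for its unit sphere, so that $\rho(v,W)=\max_g|P_Wgv|$. The orbits of $x$ and $y$ are at angular distance at least $\arccos\rho(x,y)$. All direct sums below are orthogonal.

The model case is the foliation of the unit sphere of $\C^n$ by the flat tori $T_{\bb}=\{z:|z_i|=b_i \text{ for all } i\}$, where $\bb$ is a nonnegative unit vector. By \cite[Proposition 1]{TCV}, the distance from $T_{\bb}$ to $T_{\bb'}$ is $|\bb-\bb'|$. Equivalently, the largest inner product between these two layers is $\langle\bb,\bb'\rangle$.

Now let $G$ be the group of monomial unitary matrices, whose orbits are unions of such tori. For $4^j\le n$, let $\bb^{(j)}$ have $4^j$ coordinates equal to $2^{-j}$ and the others zero. Then
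$$\rho(\bb^{(j)},\bb^{(l)})=2^{-|j-l|}.$$
So the space of orbits contains a spherical code of about $\log n$ nearly orthogonal points. Vectors of this kind are used in \cite[Sec.~3]{Green}.

We call subspaces $W_1,\dots,W_J$ a \emph{layer code of length $J$} if
\begin{equation}\label{eq:code}
\rho(W_j,W_l)\le 2^{-|j-l|}\quad\text{for } j\ne l.
\end{equation}
Its \emph{dimension} is $\min_j\dim W_j$. No orbit can be close to all the members of a long layer code.

\begin{prop}\label{prop:selberg}
Let $X_1,\dots,X_J$ be compact sets of unit vectors with $\rho(X_j,X_l)\le2^{-|j-l|}$ for $j\neq l$. For every unit vector $v$ there is a $j$ with $\rho(v,X_j)\le\sqrt{3/J}$.
\end{prop}
\begin{IEEEproof}
Choose $u_j\in GX_j$ with $|\langle v,u_j\rangle|=\rho(v,X_j)$. Each row of the Gram matrix of the $u_j$ has absolute sum at most $3$. The matrix therefore has norm at most $3$, and $\sum_j|\langle v,u_j\rangle|^2\le3$.
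\end{IEEEproof}

Layer codes can be glued together.

\begin{prop}\label{prop:glue}
Let $G$ permute the summands of $V=U_1\oplus\dots\oplus U_m$. Suppose that each $U_i$ has a layer code of length $J$ and dimension at least $k_i$ for its stabilizer, where $k_i$ is constant on $G$-orbits. Then $V$ has a layer code of length $J$ and dimension at least $\sum_i k_i$.
\end{prop}
\begin{IEEEproof}
Choose one summand in each orbit, and move its code to every other summand $U_i$ of the orbit by some $t_i\in G$. Let $W_j$ be the sum of the $j$th subspaces so obtained. If $gU_i=U_{i'}$, then $t_{i'}^{-1}gt_i$ stabilizes the chosen summand. Hence, for $w\in W_j$ and $w'\in W_l$, the components satisfy
$$|\langle gw_i,w'_{i'}\rangle|\le2^{-|j-l|}|w_i||w'_{i'}|.$$
Sum over $i$ and apply the Cauchy--Schwarz inequality.
\end{IEEEproof}

\section{Construction of Layer Codes}
\label{sec:con}

The vectors $\bb^{(j)}$ are nearly orthogonal because their supports have very different sizes, and the size of a support is preserved by the group. To pass from vectors to large subspaces we proceed in two steps.
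\begin{itemize}
\item[(i)] Select subspaces $L_1,\dots,L_J$ such that, for $j<l$, the layers through $L_j$ are thin when seen from $L_l$.
\item[(ii)] Choose $W_l$ at random inside $L_l$.
\end{itemize}

\subsection{The random step}

For a subspace $L$ with standard Gaussian vector $\gamma_L$, and a bounded set $K$, put
$$\omega_L(K)=\E\sup_{x\in K}|\langle x,\gamma_L\rangle|.$$
We use four standard facts \cite[Ch.~7]{Vershynin}, in which $K$ lies in the unit ball.
\begin{itemize}
\item[(G1)] If $L\subset L'$, then $\omega_L(K)\le\omega_{L'}(K)$.
\item[(G2)] If $K$ lies in a union of $M$ subspaces of dimension at most $k$, then $\omega_L(K)\le\sqrt k+\sqrt{2\log M}$.
\item[(G3)] If $K$ consists of real matrices of rank at most $r$, and the matrices of $L$ are supported on a fixed $a\times b$ block, then $\omega_L(K)\le\sqrt r(\sqrt a+\sqrt b)$.
\item[(G4)] If $W$ is a uniformly random $k$-dimensional subspace of $L$, then
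$$\E\sup_{x\in K}|P_Wx|\le C\,\frac{\sqrt k+\omega_L(K)}{\sqrt{\dim L}}.$$
\end{itemize}

\begin{prop}\label{prop:random}
There is an absolute constant $0<\theta<1/4$ with the following property. Let $L_1,\dots,L_J$ be subspaces of dimension at least $\theta^{-2J}$, and let $K_j$ be the union of the $G$-images of the unit ball of $L_j$. If
\begin{equation}\label{eq:thin}
\omega_{L_l}(K_j)\le\theta^{\,l-j}\sqrt{\dim L_l}\quad\text{for }j<l,
\end{equation}
then there is a layer code with $\dim W_l=\lfloor\theta^{2J}\dim L_l\rfloor$.
\end{prop}
\begin{IEEEproof}
Take $W_l\subset L_l$ at random, of the stated dimension. By (G4), $\E\,\rho(L_j,W_l)\le C\theta^{l-j}$ for $j<l$. Hence
$$\E\sum_{j<l}2^{l-j}\rho(L_j,W_l)\le 4C\theta<1$$
for small $\theta$. Fix, for each $l$, an outcome for which the sum is less than $1$. Since $W_j\subset L_j$, this gives (\ref{eq:code}).
\end{IEEEproof}

\subsection{Four families of actions}

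A \emph{classical group of degree $N$} is one of $SO(N)$, $SU(N)$ and $Sp(N)$, with $N$ large. Its natural module is $R=\D^N$, regarded as a real space, where $\D=\R$, $\C$ or $\mathbb H$ respectively. We write $\R^a_0$ for the vectors of $\R^a$ with coordinate sum zero.

We call $V$ \emph{natural} if $V\cong R^p$ as a module for a classical group $H$, and $G$ normalizes the image of $H$ in $O(V)$. We view $x\in R^p$ as an $N\times p$ matrix over $\D$. The $H$-submodule generated by $x$ has dimension $\operatorname{rank}(x)\dim R$, so \emph{$G$ preserves the rank}.

We call $V$ \emph{quadratic} if $G$ normalizes the image of a group $H$ of the following kind. Either $H=H_1$ is classical and $R_1=R_2$ is its natural module, or $H=H_1\times H_2$ is a product of two isomorphic classical groups with natural modules $R_1,R_2$. Moreover $V\cong E\otimes\R^p$ as an $H$-module, where $E\subset R_1\otimes R_2$ is irreducible and nontrivial.

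Let $\beta$ be a large absolute constant, chosen after $\theta$. Fix $J\ge2$ and put
$$q=\beta^{3J}.$$
We call $V$ \emph{good} if it has a layer code of length $J$ and dimension at least $(\dim V)/q$.

\begin{prop}\label{prop:four}
Let $d=\dim V$. Then $V$ is good in each of the following cases.
\begin{itemize}
\item[(a)] $V$ is a sum of $a\ge q$ subspaces of equal dimension that are permuted by $G$; or $V=\R^a_0\otimes F$ with $a\ge q$, and $G$ acts through $S_a\times O(F)$.
\item[(b)] $V$ is natural and $a=\min(N,p)\ge q$.
\item[(c)] $V$ is quadratic, of degree $a=N\ge q$.
\item[(d)] $d\ge q$, and the image of $G$ has a $(1/d)$-net, in operator norm, with at most $\exp(d/q)$ elements.
\end{itemize}
\end{prop}
\begin{IEEEproof}
In cases (a)--(c) put $s_l=\lfloor a\beta^{l-J-1}\rfloor$ for $1\le l\le J$. We shall find subspaces $L_l$ such that, for $j<l$,
\begin{align}
\dim L_l&\ge(s_l/a)^2d/160,\label{eq:dim}\\
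\omega_{L_l}(K_j)&\le C(s_j/s_l)^{1/4}\sqrt{\dim L_l}.\label{eq:om}
\end{align}
This suffices. Indeed $s_j/s_l\le2\beta^{j-l}$, so (\ref{eq:om}) implies (\ref{eq:thin}) for large $\beta$. Also $s_l/a\ge\beta^{-J}/2$, so (\ref{eq:dim}) gives $\theta^{2J}\dim L_l\ge2d/q$ and $\theta^{2J}\dim L_l\ge1$. Proposition~\ref{prop:random} then applies.

(a) In both situations $V$ lies in a sum of $a$ permuted blocks of a common dimension $h$. Let $L_l$ consist of the vectors of $V$ supported on the first $s_l$ blocks. Then $\dim L_l\ge(s_l-1)h$, which gives (\ref{eq:dim}). A vector of $K_j$ is supported on at most $s_j$ blocks. Project it to the first $s_l$ blocks and apply (G2):
$$\omega_{L_l}(K_j)\le\sqrt{s_jh}+\sqrt{2s_j\log(es_l/s_j)}.$$
This implies (\ref{eq:om}).

(b) Let $L_l$ consist of the matrices supported on the first $s_l$ rows if $N\le p$, and on the first $s_l$ columns otherwise. Then $\dim L_l=(s_l/a)d\ge s_l\max(N,p)$. Elements of $K_j$ have rank at most $s_j$ over $\D$, hence at most $4s_j$ as real matrices with $p$ columns. By (G3), $\omega_{L_l}(K_j)\le C\sqrt{s_j\max(N,p)}$.

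(c) Let $A_i\subset R_i$ be spanned over $\D$ by the first $s_l$ coordinate vectors, and put
$$L_l=V\cap(A_1\otimes A_2\otimes\R^p).$$
Write $\pm\epsilon_u$ and $\pm\epsilon'_u$ for the nonzero weights of $R_1$ and $R_2$. For each pair $u<u'$, the complexification of $E$ has a weight of the form $\pm\epsilon_u\pm\epsilon'_{u'}$. If $u'\le s_l/2$, its weight space lies in the complexification of $A_1\otimes A_2$. Therefore $\dim L_l\ge s_l^2p/10$. Since $d\le16N^2p$, we obtain (\ref{eq:dim}).

The vectors of $L_j$ are fixed by the subgroup of $H$ that fixes pointwise a $\D$-subspace of dimension $s_j$ in each $R_i$. Automorphisms of the classical groups permute the subgroups of this form. So each $x\in K_j$ is fixed by such a subgroup, for some subspaces $A_1',A_2'$.

If $H$ has two factors, this forces $x\in A_1'\otimes A_2'\otimes\R^p$, and we put $y=x$.

If $H$ has one factor, identify $R_1\otimes R_1$ with $\operatorname{End}_\R(R_1)$. Each of the $p$ components of $x$ commutes with the subgroup. It is thus the sum of an endomorphism of $A_1'$ and of multiplication by a scalar $\delta\in\D$ on $(A_1')^\perp$. Subtract from each component the multiplication by its scalar $\delta$ on all of $R_1$. The result is a vector $y\in A_1'\otimes A_1'\otimes\R^p$, and $|y|\le2$ because $s_j\le N/2$. The difference $x-y$ is fixed by $H$, so it is orthogonal to $V$.

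In both cases $\langle x,\gamma_{L_l}\rangle=\langle y,\gamma_{L_l}\rangle$, and $y$ has rank at most $4s_j$ as an element of $R_1\otimes(R_2\otimes\R^p)$. By (G3), $\omega_{L_l}(K_j)\le C\sqrt{s_js_lp}$, which implies (\ref{eq:om}).

(d) Here we choose subspaces $W_1,W_2,\dots$ of dimension $k=\lceil d/q\rceil$ one after another. Let $K$ be the union of the $G$-images of the unit balls of $W_1,\dots,W_{l-1}$. Replacing $G$ by its net changes $\omega_V(K)$ by at most $1$, so (G2) gives $\omega_V(K)\le C\sqrt{Jd/q}$. By (G4), some $W_l$ satisfies
$$\rho(W_j,W_l)\le C\sqrt{J/q}\le2^{-J}\quad\text{for all }j<l,$$
provided $\beta$ is large.
\end{IEEEproof}

\section{Primitive Groups}
\label{sec:prim}

An action is \emph{primitive} if the space is not a sum of two or more nonzero subspaces permuted by the group. Every irreducible module is a sum of transitively permuted \emph{blocks}, on each of which the stabilizer acts primitively. To see this, take a permuted decomposition with as many summands as possible.

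We need the following published facts.
\begin{itemize}
\item[(F1)] Every finite simple group $T$ is generated by two elements \cite{AG}. Hence $|\operatorname{Aut}T|\le|T|^2$.
\item[(F2)] If $T$ is simple, nonabelian and not alternating, and has a nontrivial complex projective representation of degree at most $d$, then $\log|T|\le C\log^2d$. This follows from the classification and \cite{LS}.
\item[(F3)] For large $m$, a nontrivial irreducible complex projective representation of $A_m$ is either the standard one, of degree $m-1$, or has degree at least $m(m-3)/2$ \cite{Rasala,Schur}.
\item[(F4)] For large $N$, a nontrivial irreducible complex representation of a classical Lie algebra of degree $N$, if it has dimension at most $N^{2.2}$, occurs in the complexification of $R$ or of $R\otimes R$. In the second case its dimension is at least $N^2/3$. See \cite[Theorem 5.1]{Lubeck}.
\end{itemize}
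The finite part of the next proof follows Collins \cite{Collins} and Green \cite[Proposition 4.2]{Green}.

\begin{prop}\label{prop:prim}
Let $G\le O(V)$ be compact and primitive, with $d=\dim V$ sufficiently large. Then one of the following holds.
\begin{itemize}
\item[(i)] $G$ has a $(1/d)$-net with at most $\exp(d^{0.96})$ elements.
\item[(ii)] $V=\R^m_0\otimes F$ with $m>d^{0.9}$, and $G\le S_m\times O(F)$.
\item[(iii)] $V$ is natural or quadratic, of degree $N\ge d^{0.46}$.
\end{itemize}
If $G$ is finite, then (i) or (ii) holds. The same is true for a finite group acting primitively on $\C^d$, with $U(F)$ in place of $O(F)$.
\end{prop}
\begin{IEEEproof}
The isotypic components of a closed normal subgroup are permuted by $G$, so there is only one. Consequently the complex irreducible constituents of that subgroup are equal or complex conjugate, and each of them is faithful.

\emph{The centre and the connected part.} Let $G^0$ be the identity component and $S=[G^0,G^0]$. Let $Z$ be a maximal abelian normal subgroup of $G$ containing the centre of $G^0$. It acts through a faithful character and its conjugate. Thus $Z$ is finite cyclic or a circle, and its centralizer $G_1$ has index at most $2$.

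A constituent of $S$ is a tensor product of nontrivial representations of its $t$ simple factors, so $t\le\log_2d$. Let $M$ be the centralizer of $S$ in $G_1$. Then $M/Z$ is finite, and $G_1/SM$ embeds in the outer automorphism group of the Lie algebra of $S$. Hence
\begin{equation}\label{eq:index}
[G:SZ]\le2\cdot6^t\,t!\,[M:Z].
\end{equation}
If $Z$ is finite, put $M'=M$. If $Z$ is a circle, it defines a complex structure on $V$, and we let $M'$ consist of the elements of $M$ with complex determinant $1$. In both cases $M'$ is finite and normal in $G$, and $M=M'Z$. Put $Z'=M'\cap Z$. By the maximality of $Z$, every characteristic abelian subgroup of $M'$ lies in $Z'$.

\emph{The finite part.} Let $Q$ be the Fitting subgroup of $M'$. If $Q$ had class at least $3$, the second last nontrivial term of its lower central series would be abelian and not central. So $Q$ has class at most $2$, and its centre is $Z'$. A faithful irreducible character $\chi$ of such a group vanishes outside the centre. Hence $|Q/Z'|=\chi(1)^2\le d^2$.

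Let $Y_1,\dots,Y_u$ be the components of $M'$, with simple quotients $T_1,\dots,T_u$. A constituent of $Y_1\cdots Y_u$ is a tensor product of nontrivial representations of degrees $d_i$. Thus $\prod d_i\le d$ and $u\le\log_2d$.

The generalized Fitting subgroup $QY_1\cdots Y_u$ contains its centralizer in $M'$ \cite[Sec.~31]{Aschbacher}, and that centralizer is therefore $Z'$. So $M'/Z'$ acts faithfully on it by automorphisms that fix $Z'$ pointwise.

We count these automorphisms. The group $Q$ is generated by $Z'$ and at most $2\log_2d$ further elements $f$. The image of $f$ lies in one of at most $d^2$ cosets of $Z'$. There are at most $d^2$ possible images in each coset, because $f^{|Q/Z'|}$ is fixed and $Z'$ is cyclic. An automorphism of the perfect group $Y_1\cdots Y_u$ is determined by its action on $\prod T_i$. With (F1) we get
\begin{equation}\label{eq:M}
[M:Z]\le d^{\,8\log_2d}\,u!\prod_i|T_i|^2.
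\end{equation}

Suppose that some $T_i$ is $A_m$ with $m>d^{0.9}$. By (F3), $Y_i=A_m$ and it acts by copies of the standard representation. There is only one such component, as $\prod d_i\le d$, so it is normal in $G$. Therefore $V=\R^m_0\otimes F$. Each $g\in G$ acts on $A_m$ as conjugation by some $\sigma\in S_m$. Then $(\sigma\otimes1)^{-1}g$ commutes with $A_m$, and so belongs to $1\otimes O(F)$. This is (ii).

Otherwise (\ref{eq:index}), (\ref{eq:M}) and (F2) give
\begin{equation}\label{eq:small}
\log[G:SZ]\le Cd^{0.9}\log^2d.
\end{equation}

\emph{Small $S$.} Each simple coroot of $S$ acts on $V$ with eigenvalues of modulus at most $d$, and the rank of $S$ is at most $d$. Every element of $S$ is conjugate into a maximal torus, so it equals $\exp X$ with $X$ in the Lie algebra and $\|X\|\le2\pi d^2$. The exponential is $1$-Lipschitz on skew-symmetric matrices. Hence $SZ$ has a $(1/d)$-net of size at most $(Cd^3)^{\dim S+1}$. If $\dim S\le d^{0.95}$, this and (\ref{eq:small}) give (i).

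\emph{Large $S$.} If $\dim S>d^{0.95}$, some simple factor $H_1$ has dimension at least $d^{0.94}$. Its Lie algebra is classical, of degree $N\ge d^{0.46}$, so $d\le N^{2.2}$ and (F4) applies. The factor has at most two conjugates in $G$, since $N^3>d$. If it is normal, then $V$ is natural or quadratic. If it has a second conjugate $H_2$, both act through their natural modules, since $N^3/3>d$. Then $V$ is quadratic for the normal subgroup $H_1H_2$. This is (iii).

For finite $G$ the group $S$ is trivial. In the complex case all constituents of a normal subgroup are equal, $Z$ consists of scalars and $G_1=G$. The rest of the argument is unchanged.
\end{IEEEproof}

\section{Layer Codes for Arbitrary Compact Groups}
\label{sec:gen}

Not every module is good, since a group can be transitive on a sphere of any dimension. The next proof shows that each piece left over contributes little to the dimension of the orbit space.

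\begin{prop}\label{prop:main}
There is an absolute constant $B>1$ with the following property. Let $G\le O(V)$ be compact, let $c=\dim V/G$, and let $J\ge2$ satisfy $B^J\le c$. Then $V$ has a layer code of length $J$ and dimension at least $c/B^J$.
\end{prop}
\begin{IEEEproof}
Take $B=\beta^{99}$, so that $B^J=q^{33}$. Write $V$ as a sum of irreducible modules. Let $U$ be one of them, with $m$ primitive blocks of dimension $h$.

If $m\ge q$, then $U$ is good by Proposition~\ref{prop:four}(a). If $m<q$ and $h<q^{30}$, we call $U$ a \emph{small piece}. Its dimension is less than $q^{31}$.

Suppose that $m<q$ and $h\ge q^{30}$. Apply Proposition~\ref{prop:prim} to the stabilizer of a block. We have $h^{0.96}\le h/q$ and $h^{0.46}\ge q^{13}$. So, unless the block is natural, it is good by Proposition~\ref{prop:four}(a), (c) or (d). Then $U$ is good by Proposition~\ref{prop:glue}.

\emph{Collecting the natural blocks.} For each remaining $U$, choose a block. Its stabilizer contains $G^0$, so the classical group acting on it corresponds to a simple ideal $\s$ of the Lie algebra of $G$. This ideal is normalized by the stabilizer. Label the block by $\s$, and its image under $g$ by $\operatorname{Ad}(g)\s$. Note that $\s$ has at most $m<q$ conjugates.

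Let $V_\s$ be the sum of all blocks with label $\s$, taken over all the remaining modules $U$. The spaces $V_\s$ are mutually orthogonal and permuted by $G$. Each is natural for its stabilizer, say $V_\s\cong R^p$, with degree $N\ge q^{13}$.

If $p\ge q$, the sum of the $G$-images of $V_\s$ is good, by Propositions~\ref{prop:four}(b) and~\ref{prop:glue}. If $p<q$, we call this sum a \emph{narrow piece}.

We now have a decomposition into invariant subspaces
$$V=V_{\rm good}\oplus V_{\rm small}\oplus V_{\rm narrow},$$
and $V_{\rm good}$ is good by Proposition~\ref{prop:glue}. Let $\ell$ be the total number of small and narrow pieces.

\emph{The dimension of the orbit space.} Let $\s\neq\s'$ be two labels occurring in $V_{\rm narrow}$. The commutant of $\s'$ on $V_{\s'}$ has dimension at most $4q^2$, which is less than $\dim\s$. So $\s$ acts trivially on $V_{\s'}$. The classical groups therefore act independently on the summands of $V_{\rm narrow}$.

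For $p<N$, an orbit of a classical group on $R^p$ is determined by the $p\times p$ Gram matrix over $\D$. Its orbit space thus has dimension at most $4p^2$. Each narrow piece has fewer than $q$ summands, so it contributes at most $4q^3$ to $\dim V_{\rm narrow}/G$. The orbit of a vector has dimension at least that of the orbit of its projection to $V_{\rm narrow}$. Hence
\begin{equation}\label{eq:c}
c\le\dim V_{\rm good}+q^{31}\ell.
\end{equation}

\emph{The code.} Divide the $\ell$ pieces into $J$ families, each with at least $\lfloor\ell/J\rfloor$ members. Choose a line in each piece, and let $W_j'$ be spanned by the lines of the $j$th family. Then $\rho(W'_j,W'_l)=0$ for $j\ne l$. Glue this code to that of $V_{\rm good}$. By (\ref{eq:c}), and since $J\le q$, the result has dimension at least
$$\frac{\dim V_{\rm good}}{q}+\Big\lfloor\frac \ell J\Big\rfloor\ge\frac c{q^{32}}-1\ge\frac c{q^{33}}.$$
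\end{IEEEproof}

\section{Bounds on the Width and the Diameter}
\label{sec:bounds}

\subsection{Cylindrical width}

\begin{prop}\label{prop:cyl}
Let $G\le O(d)$ be compact, $c=\dim\R^d/G$ and $1\le k\le c$. For every unit vector $v$ there is a $k$-dimensional subspace $W$ satisfying (\ref{eq:cyl}). If $G\le U(d)$ is finite and $k\le d$, the same holds, with $c=d$, for a complex subspace of complex dimension $k$.
\end{prop}
\begin{IEEEproof}
Put $J=\lfloor\log_B(c/k)\rfloor$. If $J<2$, the bound is trivial for large $C$. Otherwise Proposition~\ref{prop:main} gives a layer code of dimension at least $k$. By Proposition~\ref{prop:selberg}, one of its members has $\rho(v,W_j)\le\sqrt{3/J}$. Take for $W$ any $k$-dimensional subspace of $W_j$.

In the complex case, adjoin the scalar $i$ to $G$ and apply the real result in $\R^{2d}$, with a subspace $W$ of dimension $2k$. The operator $P_W+P_{iW}$ is complex linear, and its quadratic form is at least $|w|^2$ for $w\in W$. Its eigenvectors with eigenvalue at least $1$ therefore span a complex subspace $W'$ of complex dimension at least $k$. Finally $P_{W'}\le P_W+P_{iW}$, so $\rho(v,W')\le\sqrt2\,\rho(v,W)$.
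\end{IEEEproof}

The bound is optimal for every $k$. We recall the example from \cite{Green,SSZ}. Let $G$ be the group of signed permutations, and let
$$v_i=\frac{\lambda}{\sqrt{\max(i,k)}},\qquad \lambda^{-2}=1+\sum_{k<i\le d}\frac1i.$$
Given $W$ of dimension $k$, order the coordinates so that $\sigma_i=|P_We_i|$ is nonincreasing. Since $\sum\sigma_i^2=k$ and $\sigma_i\le1$, we have $v_i\ge\lambda\sigma_i/\sqrt k$. Take expectations in the inequality $\rho(v,W)|\gamma_W|\ge\sum_iv_i|\langle\gamma_W,e_i\rangle|$. This gives
$$\rho(v,W)\ge\lambda\sqrt{2/\pi}\ge\sqrt{\frac{2/\pi}{1+\log(d/k)}}.$$

\subsection{Diameter of the quotient}

\begin{prop}\label{prop:diam}
Every compact $G\le O(d)$ satisfies (\ref{eq:diam}), with $\alpha=\log2/\log B$. If $d$ is sufficiently large and $G$ is not transitive on $S^{d-1}$, then $\diam(S^{d-1}/G)\ge\pi/4$.
\end{prop}
\begin{IEEEproof}
Put $J=\lfloor\log_Bc\rfloor$. If $J<2$, the right side of (\ref{eq:diam}) is negative. Otherwise Proposition~\ref{prop:main} gives nonzero subspaces with $\rho(W_1,W_J)\le2^{1-J}\le4c^{-\alpha}$. Now use $\arccos\rho\ge\pi/2-2\rho$.

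For the second statement we need unit vectors $x,y$ with $\rho(x,y)\le1/\sqrt2$. If the action is reducible, take them in orthogonal invariant subspaces. If it has $m\ge2$ blocks, take $x$ in one block and $y$ with components of equal length in all of them.

If it is primitive, apply Proposition~\ref{prop:prim}. Unless $V$ is natural, Proposition~\ref{prop:four} with $J=2$ gives $\rho(x,y)\le1/2$. If $V\cong R^p$ is natural, then $p\ge2$, because the classical group is transitive when $p=1$. Take $x$ of rank one, and $y$ of rank two with equal singular values. As $G$ preserves the rank, $\rho(x,y)\le1/\sqrt2$.
\end{IEEEproof}

For even $d$, the value $\pi/4$ is attained by $O(d/2)\wr S_2$. The error in (\ref{eq:diam}) cannot decay faster than a power of $c$. Indeed, the monomial group of Sec.~\ref{sec:fol} has $c=n$. It is irreducible and contains the scalars, so Schur's orthogonality relations show that any two orbits contain points with inner product at least $1/\sqrt n$.

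\section{Transitive Sets in Small Cubes}
\label{sec:cube}

We now replace the subspaces of a layer code by orthonormal systems that are almost complete. The few missing directions are absorbed by Olevskii's method \cite{Olevskii}, in the form used by Bourgain \cite{Bourgain}.

\begin{prop}\label{prop:cube}
Let $G$ be a finite subgroup of $O(d)$ or $U(d)$, and let $v$ be a unit vector. Then $\R^d$, respectively $\C^d$, has an orthonormal basis satisfying (\ref{eq:cube}).
\end{prop}
\begin{IEEEproof}
We may assume that $d$ is large. In this proof put
$$J=\lfloor(\log d)/1000\rfloor,\qquad s_j=16^{J+j},$$
so that $s_J\le d^{0.01}$. We construct orthonormal systems $\BB_1,\dots,\BB_J$ with
\begin{equation}\label{eq:systems}
|\BB_j|\ge(1-2^{-J})d,\qquad \rho(\BB_j,\BB_l)\le2^{-|j-l|}\quad(j\ne l).
\end{equation}

\emph{Spreading a row.} Fix a family of orthogonal subspaces permuted by a group. A \emph{row} is a list of at least $s_J$ unit vectors lying in distinct members of the family. To spread it at level $j$, cut it into segments of lengths $s\in[s_j,2s_j)$. Transform each segment by the orthogonal matrix with entries
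$$s^{-1/2}\big(\cos(2\pi ab/s)+\sin(2\pi ab/s)\big),\qquad0\le a,b<s.$$
Each new vector is supported on fewer than $2s_j$ members of the family, and its components have length at most $\sqrt{2/s_j}$. Hence vectors $w,w'$ of levels $j<l$, from any two rows, satisfy
$$\rho(w,w')\le\sqrt{2s_j}\,\sqrt{2/s_l}\le2^{j-l}.$$

Decompose the space into irreducible modules, and these into primitive blocks.

\emph{Blocks of dimension at most $\sqrt d$.} Let $V_0$ be their sum. If $\dim V_0<d^{0.6}$, discard $V_0$. Otherwise list an orthonormal basis of $V_0$ block by block, and group the positions by their residue modulo $\lceil\sqrt d\,\rceil$. Each residue class is a row. Spread every row at level $j$ and put the resulting vectors in $\BB_j$.

\emph{Blocks of dimension $h>\sqrt d$.} Choose one block in each $G$-orbit, and apply Proposition~\ref{prop:prim} to its stabilizer.

In case (i), take $J$ independent uniformly random orthonormal bases of the block. Let $w,w'$ belong to different bases, and put $\tau=2^{-J-1}$, so that $\tau^2\ge h^{-0.003}/4$. For fixed $g$, the probability that $|\langle gw,w'\rangle|>\tau$ is at most $C\exp(-h\tau^2/C)$. There are at most $(Jh)^2\exp(h^{0.96})$ triples $(w,w',g)$ with $g$ in the net. So some choice of bases has $\rho(w,w')\le\tau+1/h\le2^{-J}$ for all such pairs. Put the $j$th basis in $\BB_j$.

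In case (ii), the block is $\R^m_0\otimes F$ with $m>d^{0.45}$. For each $f$ in an orthonormal basis of $F$, spread the row $e_1\otimes f,\dots,e_m\otimes f$ of $\R^m\otimes F$ at level $j$. From each segment discard the vector with index $a=0$. The others have coordinate sum zero, so they lie in the block, and we put them in $\BB_j$. They span all but a fraction at most $1/s_j$ of the block.

Move these systems to the other blocks of the orbit by elements of $G$. As in Proposition~\ref{prop:glue}, the bounds on $\rho$ persist. Vectors from different invariant subspaces have $\rho=0$. The fraction of dimensions discarded is at most $d^{-0.4}+16^{-J}\le2^{-J}$. This proves (\ref{eq:systems}).

\emph{Completing the basis.} By Proposition~\ref{prop:selberg}, some $\BB_j$ has $\rho(v,\BB_j)\le\sqrt{3/J}$. Complete it to an orthonormal basis with at most $2^{-J}d$ extra vectors. Attach to each extra vector its own set of $2^J-1$ vectors of $\BB_j$; there are enough of them.

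Transform each resulting group of $2^J$ vectors by the orthogonal Haar matrix, assigning the constant Haar function to the extra vector. Every new vector has coefficient $2^{-J/2}$ on the extra vector. Its other nonzero coefficients have moduli $2^{-1/2},2^{-1},\dots,2^{-J/2}$, whose sum is less than $3$. Hence each vector $w$ of the final basis satisfies
$$\rho(v,w)\le2^{-J/2}+3\sqrt{3/J}\le C/\sqrt{\log d}.$$
\end{IEEEproof}

The example of Sec.~\ref{sec:bounds} with $k=1$ shows that the order of (\ref{eq:cube}) cannot be improved, even for a single basis vector.

\section{Conclusion}

Selecting well separated layers is possible for the orbits of any compact group of orthogonal matrices. The length and the dimension of the resulting code depend only on the dimension of the orbit space. This gives the optimal order of the cylindrical width of an orbit in every codimension up to that dimension, and shows that the diameter of the quotient tends to $\pi/2$ at a polynomial rate. A variant with orthonormal systems gives the optimal order for the side of a cube containing a finite transitive set. We have not determined the best exponent in (\ref{eq:diam}), which lies in $(0,1/2]$, and we do not know whether the classification of finite simple groups can be avoided.

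\end{document}
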